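# Resonance overlap and equidistribution for nearly integrable twist maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Call an area-preserving map of the two-torus *nearly ergodic* if most of its orbits are almost uniformly distributed. We ask in which topologies such maps accumulate on the integrable shear $(x,y)\mapsto(x+y,y)$. They do so in $C^1$, and KAM theory forbids it in $C^r$ for $r>3$. Chirikov's resonance overlap criterion predicts global transport for $r<5/2$. We prove this prediction. Specifically: (1) for every $r<5/2$ we construct smooth twist maps, arbitrarily $C^r$-close to the shear, most of whose orbits equidistribute in polynomial time; (2) we show that a rapidly oscillating random potential, once chosen and fixed, mixes small boxes of phase space in the presence of polynomially small noise of any order; (3) we open a passage through each low-order resonance; (4) we replace the noise by a deterministic perturbation.

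## 1. Introduction

We begin with the problem and the statement of the results. The last subsection fixes the parameters used throughout.

### 1.1. Motivation

The orbits of an integrable twist map lie on invariant circles. The standard physical account of their breakdown is Chirikov's [4]. Each Fourier mode of a perturbation creates resonant islands, and once the islands overlap, a typical orbit should wander through the whole phase space.

The criterion makes a prediction about smoothness. Take a potential of size $K^{-r-1}$ made of about $K$ modes of order $K$ with random phases, so that the perturbation of the map is bounded in $C^r$. Each mode has amplitude $K^{-r-3/2}$ and creates islands of width $K^{-r/2-3/4}$. The resonances are about $K^{-2}$ apart, so they overlap when $r<5/2$.

Rigorous work has mostly concerned invariant circles. Herman [7] proved that suitable circles survive perturbations that are small in $C^r$, $r>3$, and that a prescribed circle can be destroyed for $r<3$. All circles can be destroyed at once for $r<2$; see also [11]. Absence of circles, however, does not say that most orbits move.

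Tang and Li [9] recently proved that $C^1$-generic volume-preserving diffeomorphisms are ergodic, which gives ergodic maps $C^1$-close to the shear. For overlapping waves with random phases, Bénisti and Escande [1] and Elskens and Pardoux [6] obtain diffusion of the velocity after averaging over the phases. In our scaling, these diffusion results concern action displacements that tend to zero. We know of no published result giving transport of most orbits over a distance of order one for $r>1$.

### 1.2. The set-up and the main results

Let $\mathbb T=\mathbb R/\mathbb Z$. A potential $W:\mathbb T\to\mathbb R$ defines the area-preserving map

$$F_W(x,y)=\big(x+y+W'(x),\ y+W'(x)\big)$$

of $\mathbb T^2$, and $F_0$ is the shear. Lifted orbits satisfy $y_t=x_t-x_{t-1}$ and $x_{t+1}-2x_t+x_{t-1}=W'(x_t)$. The involution $(x,y)\mapsto(x-y,-y)$ conjugates $F_W$ to its inverse.

**Theorem 1.** *Let $1\le r<5/2$ and let $m\ge3$ be an integer. There are $c,C>0$ with the following property. For every small $\varepsilon>0$ there exist a smooth potential $W$, a smooth Hamiltonian diffeomorphism $h$ of $\mathbb T^2$ and an integer $N\le\varepsilon^{-C}$ such that the twist map $g=F_W\circ h$ satisfies*

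$$\|g-F_0\|_{C^r}\le\varepsilon,\qquad \|h-\mathrm{id}\|_{C^m}\le\varepsilon,$$

*and, for every Lipschitz function $\varphi$,*

$$\Big\|\frac1N\sum_{t<N}\varphi\circ g^t-\int\varphi\Big\|_{L^2(\mathbb T^2)}\le\varepsilon^{c}\operatorname{Lip}(\varphi).\tag{1.1}$$

Projecting onto the invariant functions gives the same bound for the Birkhoff limit of $\varphi$. Applying (1.1) and Chebyshev's inequality to tent functions of radius $\varepsilon^{c/5}$ gives the following.

**Corollary 1.** *Outside a set of area $O(\varepsilon^{c/5})$, the first $N$ points of every orbit of $g$ are $O(\varepsilon^{c/5})$-dense in $\mathbb T^2$.*

The theorem covers the whole range predicted by the overlap criterion. We do not claim that $g$ is exactly ergodic, and we prove nothing for $5/2\le r\le3$.

### 1.3. The Markov operator and an overview of the proof

The perturbation has three parts: a random potential $V_*$ of short wavelength, whose resonances overlap; a coarse potential $V$, which carries orbits across the low-order resonances; and the map $h$, which translates each cell of a very fine grid by its own tiny random vector.

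Redrawing some of these vectors at every step gives a Markov operator $Q$. Like the operators obtained in [5, Section 2] by resampling the hidden part of a measure-preserving system, it leaves the measure invariant. We first prove equidistribution for $Q$. We then show that an orbit of $g$ almost never uses one of the redrawn cells twice, so that it has nearly the law of the chain.

Coupling up to the first self-intersection is familiar from stochastic acceleration [8]. Tang and Li [9] use it for the finest scale of a random perturbation, together with $L^2$ bounds obtained from the separation of two nearby points, and both devices appear below. The use of tiny noise amplified by stretching is due to Blumenthal, Xue and Young [3].

Such a coupling is not available for $V_*$ itself, since an orbit meets each of its values many times before its action changes appreciably. Section 2 therefore proves local estimates whose failure probability is smaller than any prescribed power, so that they hold simultaneously across phase space. Section 3 constructs $V$, Section 4 treats $Q$, and Section 5 proves Theorem 1.

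### 1.4. Parameters and conventions

Choose $a\in(0,1)$ so that $s:=2+\frac{3}{2(1+a)}>r+1$. This is where $r<5/2$ is used. For a large integer $T$ set

$$\ell=T^{-1-a},\qquad \rho=\ell/T,\qquad L=\lfloor T^{a/1000}\rfloor,\qquad \lambda=\lceil\log T\rceil^2 .$$

Then $\ell^{s-1}=\rho\,T^{-1/2}$.

We write $\lesssim$ for inequality up to a constant and $\prec$ for inequality up to a power of $\log T$. A quantity is *negligible* if it is $O(T^{-E})$ for every $E$. An event holds *overwhelmingly* if its complement has negligible probability. All such bounds are uniform in the points and times involved, so polynomially many overwhelming events may be intersected.

Fix $\psi\in C_c^\infty(-\frac12,\frac12)$ with $\int\psi'^2=1$. A *standard field* $U$ is the convolution of $\psi$ with white noise on a circle of length between $2$ and $T^3$. Its restrictions to sets at distance at least $1$ are independent. The covariance $\kappa$ of $U'$ satisfies

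$$\kappa(0)=1,\qquad \kappa(\xi)=0\ \text{ for }|\xi|\ge1,\qquad 1-\kappa(\xi)\asymp1-\kappa(\xi)^2\asymp\min(1,\xi^2).$$

Let $X_0,\dots,X_{n-1}$ be fixed points, $n\le T^2$, and let $I$ be the number of ordered pairs of indices, equal ones included, whose points are at distance at most $1$. Then overwhelmingly

$$\Big|\sum_{t<n'}U^{(i)}(X_t+u)\Big|\le I^{1/2}\log T\qquad\text{for all }u,\ n'\le n,\ i\le5.\tag{1.2}$$

Indeed, each sum is a smooth stationary Gaussian process in $u$, and it and its derivative have variance $O(I)$.

## 2. Independent random kicks

The goal of this section is Proposition 5, which concerns a model with a new potential at each step. Its notation is local to the section.

### 2.1. Definitions

Let $\mathbb M=(\mathbb R/T\mathbb Z)\times(\mathbb R/T^2\mathbb Z)$ and $S(X,Y)=(X+Y/T,Y)$. Fix a constant $A$.

- A *kick* is a map $(X,Y)\mapsto(X,Y+T^{-1/2}G_t(X))$, where the $G_t$ are derivatives of independent standard fields.
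- A *drift* is a non-random area-preserving diffeomorphism $S_t$ with $\|S_t-S\|_{C^1}\lesssim L^{-20}/T$.
- A *blur* is a non-random doubly stochastic kernel that has density at most $T^A$ and moves points by at most $1$.

A *step* is a kick followed by a drift. A *window of length* $\tau$, where $L\le\tau\le L^2$, consists of $\tau T$ steps followed by a blur.

The values of the $G_t$ along one trajectory are independent standard normal variables. If all drifts equal $S$, the position after $\tau T$ steps from $z$ has a Gaussian law $P_\tau(z,\cdot)$ with covariance comparable to $\operatorname{diag}(\tau^3,\tau)$. This kernel is doubly stochastic, its density is $O(\tau^{-2})$, and

$$\|P_\tau(z,\cdot)-P_\tau(z',\cdot)\|_1\lesssim|X-X'|\,\tau^{-3/2}+|Y-Y'|\,\tau^{-1/2}.\tag{2.1}$$

For the same kick values, general drifts change the trajectory by $o(1)$.

A *pair* consists of two trajectories $Z_t,Z'_t$ moved by the same kicks and drifts. They start independently, within distance $5$ of a given point $z$, with densities at most $T^A$. Write $(\xi_t,\upsilon_t)\in\mathbb R^2$ for their lifted difference. The two kick values at time $t$ can be realized as

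$$g_t\qquad\text{and}\qquad\kappa(\xi_t)g_t+\sqrt{1-\kappa(\xi_t)^2}\;\zeta_t,\tag{2.2}$$

with all $g_t,\zeta_t$ independent standard normal variables.

### 2.2. Separation of a pair

**Proposition 1.** *Overwhelmingly, each block of $2\lambda^3T$ consecutive steps among the first $L^2T$ contains $T/3$ consecutive steps with $|\xi_t|>1$.*

*Proof.* We use a modified $L^2$ norm, as in the theory of hypocoercivity [10]. The density of $(Z_t,\xi_t,\upsilon_t)$ on $\mathbb M\times\mathbb R^2$ is always at most $T^{2A}$. Start at the beginning of a block, kill the pair when $|(\xi,\upsilon)|>\lambda$, and let $u_t$ be the surviving density.

The averaged kick is a Gaussian convolution $\mathcal K$ in $(Y,\upsilon)$. By (2.2), its Fourier multiplier lies between $0$ and $\exp(-(1-\kappa(\xi)^2)k^2/2T)$, where $k$ is dual to $\upsilon$. Put

$$\mathcal E(u)=\langle u,(1-\mathcal K)u\rangle,\quad \omega=\frac{\xi\upsilon}{\xi^2+\upsilon^2},\quad n_t=\|u_t\|_2^2,\quad d_t=n_t-n_{t+1},\quad \mu_t=\langle u_t,\omega u_t\rangle .$$

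Then $\mathcal E(\mathcal Ku_t)\le\mathcal E(u_t)\le d_t$. We follow $\mu_t$ through one step.

Since $|\partial_\upsilon\omega|\le1/|\xi|$, a kick changes $\omega$ by $O(T^{-1/2})$ in root mean square. The difference formula for the Dirichlet form $\mathcal E$ then gives $\mathcal E(\omega v)^{1/2}\lesssim\mathcal E(v)^{1/2}+T^{-1/2}\|v\|_2$. So the kick changes $\mu_t$ by at most

$$|\langle(1-\mathcal K)u_t,\ \omega(u_t+\mathcal Ku_t)\rangle|\lesssim d_t+(d_tn_t/T)^{1/2}.$$

Next, $\upsilon\,\partial_\xi\omega=\upsilon^2(\upsilon^2-\xi^2)/(\xi^2+\upsilon^2)^2$. Hence a drift increases $\omega$ by at least $T^{-1}(0.6-\mathbf 1_{|\upsilon|\le3|\xi|})$. For $v$ supported in $|\xi|\le\lambda$ we have

$$\int_{|\upsilon|\le3|\xi|}v^2\le\tfrac1{10}\|v\|_2^2+C\lambda^2T\,\mathcal E(v).$$

To see this, split $v$ at the frequency $|k|=c_0/|\xi|$, with $c_0$ small. The square of the low part is at most $c_0|\xi|^{-1}\int v^2\,d\upsilon$ pointwise. On the high part, the multiplier of $1-\mathcal K$ is $\gtrsim1/(\lambda^2T)$.

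Killing changes $\mu_t$ by at most $d_t$. Altogether,

$$\mu_{t+1}-\mu_t\ge\frac{n_t}{4T}-C\lambda^2d_t .$$

The quantity $C\lambda^2n_t-\mu_t$ is comparable to $\lambda^2n_t$ and decreases by at least $n_t/4T$ per step. After $\lambda^3T$ steps, therefore, $n_t\lesssim T^{2A}e^{-c\lambda}$. The surviving region has polynomial volume, so survival has negligible probability.

Overwhelmingly, $\upsilon$ varies by at most $\lambda/10$ during any $T$ steps. Consider the $T$ steps after a time with $|(\xi,\upsilon)|>\lambda$. If $|\upsilon|\le\lambda/4$ at that time, then $|\xi|>1$ throughout. Otherwise $\xi$ is monotone and crosses $[-1,1]$ in $O(T/\lambda)$ steps. ∎

**Proposition 2.** *For $LT\le t\le L^2T$ and $\eta>0$, the probability that $|Z_t-Z'_t|\le\eta$ is at most $T^{10}\eta^2$ plus a negligible quantity.*

*Proof.* Suppose that $|\xi|>1$ at two given consecutive steps. The four kick values are then independent. For each trajectory, the first kick and drift give $X$ a conditional density $O(T^{3/2})$, and the second kick gives $Y$ a conditional density $O(T^{1/2})$. The law of the pair on this event thus has density $O(T^4)$, and later steps preserve the bound.

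By Proposition 1, overwhelmingly there are two such steps before time $LT$. Sum over their position, and note that the set $\{|Z-Z'|\le\eta\}$ has volume $O(T^3\eta^2)$. ∎

**Proposition 3.** *Let $L\le\tau\le L^2$ and let $\mathcal G$ be generated by $Z_0$ and all the $g_t$. Overwhelmingly, the conditional law of $Z'_{\tau T}$ given $\mathcal G$ is within $O(\tau^{-1/25})$ of $P_\tau(z,\cdot)$ in total variation.*

*Proof.* We first count the steps with $|\xi_t|\le1$. Up to an error $O(1)$, the process $\upsilon_t$ is a Brownian motion run with a clock that advances by $2(1-\kappa(\xi_t))/T$ per step. Cut time into blocks of $2\lambda^3T$ steps. Overwhelmingly, in each block $\upsilon$ varies by $\prec1$ and, by Proposition 1, the clock advances by at least $1/2$.

The time that Brownian motion spends in an interval of length $O(\tau^{1/4})$ before time $4\tau$ has mean $O(\tau^{3/4})$ from any starting point. It therefore has an exponential tail on that scale. So, overwhelmingly, only $\prec\tau^{3/4}$ blocks contain a time with $|\upsilon|\le\tau^{1/4}$. In every other block, $\xi$ is monotone and spends $O(T\tau^{-1/4})$ steps in $[-1,1]$. The total count is $\prec\tau^{3/4}T$.

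Let $Z''$ start at $z$ and move with kick values $\zeta_t$ and drift $S$. It is independent of $\mathcal G$. By (2.2), the kicks of $Z'$ and $Z''$ agree unless $|\xi_t|\le1$. Hence, overwhelmingly and at all times,

$$|Y'-Y''|\prec\tau^{3/8},\qquad |X'-X''|\prec\tau^{11/8},\qquad|\upsilon|\prec\tau^{1/2}.\tag{2.3}$$

By Markov's inequality, outside a negligible event in $\mathcal G$ these bounds also fail with negligible conditional probability.

Put $\tau'=\lfloor\tau^{19/20}\rfloor$ and $t'=(\tau-\tau')T$. The conditional probability that $|X''_{t'}-X_{t'}|\le\tau^{1.46}$ is $O(\tau^{-1/25})$. If this does not happen, (2.3) gives $|\xi_t|>1$ for $t'\le t\le\tau T$. We may therefore assume that $Z'$ uses the kick values $\zeta_t$ during the last $\tau'T$ steps.

From any point $p$, these steps produce a law within $O(L^{-10})$ of $P_{\tau'}(p,\cdot)$. Indeed, with drift $S$ the endpoint is an invertible affine function of the projection of $(\zeta_t)$ onto a two-plane. Condition on the orthogonal component. Since $\|S^t\|\lesssim L^2$, the discrete Gronwall inequality shows that the true drifts change this function by $O(L^{-10})$ in $C^1$. The inverse of its linear part is bounded, so a change of variables proves the claim.

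By (2.1) and (2.3), $\|P_{\tau'}(Z'_{t'},\cdot)-P_{\tau'}(Z''_{t'},\cdot)\|_1\prec\tau^{-1/20}$. The average of the second kernel is $P_\tau(z,\cdot)$. ∎

### 2.3. Loss of memory for fixed kicks

Fix the kicks in a window and average only over its blur. This gives a random doubly stochastic operator $\mathcal Q$ acting on densities. Let $\mathcal P$ be the operator on densities defined by $P_\tau$.

**Proposition 4.** *For every non-random function $u$ with $|u|\le T^A$,*

$$\mathbb E\|\mathcal Qu-\mathcal Pu\|_2^2\lesssim L^{-1/50}\|u\|_2^2+\text{negligible}.$$

*Proof.* The value $\mathcal Qu(z)$ is the mean of $u$ at the end of the reversed trajectory from $z$, which begins with the adjoint blur. After the reflection $Y\mapsto-Y$, inverse kicks are kicks and inverse drifts are drifts. Absorb the first drift into the initial condition and append one application of $S$ at the end. Two reversed trajectories with independent blurs then form a pair, and Proposition 3 applies.

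Let $Z,Z'$ be their endpoints. Let $\nu$ be the law of $Z'$ given $\mathcal G$, and let $\pi$ be the corresponding Gaussian law, so that $\pi(u)=\mathcal Pu(z)$. Then

$$\mathbb E\|\mathcal Qu-\mathcal Pu\|_2^2=\int\mathbb E\big[(u(Z)-\pi(u))(\nu(u)-\pi(u))\big]\,dz .$$

We have $|\nu(u)-\pi(u)|^2\le\|\nu-\pi\|_1\,(\nu+\pi)(u^2)$. By double stochasticity, each of $\mathbb E\,u(Z)^2$, $\mathbb E\,\nu(u^2)$ and $\pi(u^2)$ integrates in $z$ to $\|u\|_2^2$. Apply the Cauchy–Schwarz inequality. The exceptional event of Proposition 3 contributes negligibly, because $\mathbb M$ has area $T^3$. ∎

**Proposition 5.** *For every $E$ there is $n=n(A,E)$ with the following property. Let $|z|,|z'|\le5$. Apply to $\delta_z$ and $\delta_{z'}$ a blur, followed by windows of lengths $\tau_k=L\lambda^{2k}$, $k=1,\dots,n$. With probability $1-O(T^{-E})$ over the kicks, the two resulting densities are at $L^1$ distance at most $1$.*

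*Proof.* Let $u_k,u'_k$ be the densities after $k$ windows, and let $\mathcal F_k$ be generated by the kicks used so far. The densities are bounded by $T^A$, and $\|u_k-u'_k\|_1$ does not increase. Proposition 4 gives

$$\mathbb E\big[\|u_k\|_2^2\mid\mathcal F_{k-1}\big]\lesssim L^{-2}+L^{-1/50}\|u_{k-1}\|_2^2 .$$

Iterating, we find $n_0=n_0(A)$ such that $\mathbb E[\|u_{k-1}\|_2^2\mid\mathcal F_{k-n_0}]\lesssim L^{-2}$. The same holds for $u'$.

Let $B_k=\{|X|\le\tau_k^{3/2}\log T,\ |Y|\le\tau_k^{1/2}\log T\}$. Its area is $\prec L^2$. Call $k$ *successful* if

$$\|(\mathcal Q_k-\mathcal P_k)(u_{k-1}-u'_{k-1})\|_{L^1(B_k)}\le\tfrac12 .$$

By Proposition 4 and the Cauchy–Schwarz and Markov inequalities, the probability of failure given $\mathcal F_{k-n_0}$ is $\prec L^{-1/50}$. For $n$ large, one of $n_0,2n_0,\dots$ is thus successful with probability $1-O(T^{-E})$.

Overwhelmingly, every $u_k$ and $u'_k$ has mass $o(1)$ outside $B_k$. Then (2.1) gives $\|\mathcal P_k(u_{k-1}-u'_{k-1})\|_1=o(1)$. At a successful index, therefore, $\|u_k-u'_k\|_1\le\frac12+o(1)$. ∎

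## 3. The coarse potential

A fixed potential of wavelength $\ell$ imitates independent kicks along an orbit that avoids its own past at that scale. For the shear this fails in a band around each rational of denominator up to about $T$, and these bands separate the torus. In this section we construct a map for which the usable orbits form a connected set.

### 3.1. Sums along orbits

Set

$$H=L^3T,\qquad \delta=\frac1{LH},\qquad \Omega=T^{-1-a/3},\qquad \theta=L^{-300},\qquad \Lambda=\lambda^5,\qquad k_j=\Lambda^j .$$

Choose $J$ with $\Lambda^2H\le k_J<\Lambda^3H$; then $J\le\log T$. Let $U_j$ be independent standard fields of period $k_j$, and put

$$V_j(x)=\Omega^2k_j^{-3/2}U_j(k_jx),\qquad V=\sum_{j=1}^JV_j,\qquad f_j=F_{V_1+\dots+V_j},\qquad f=f_J,$$

with $f_0=F_0$. Overwhelmingly, $\|V\|_{C^{7/2}}\prec(\Omega H)^2$, which is at most a negative power of $T$.

For a sequence $x=(x_t)_{0\le t<n}$, let $\operatorname{var}x=\sum|x_{t+1}-x_t|$. Let $I_k(x)$ count the ordered pairs $(t,t')$ for which $x_t$ and $x_{t'}$ are within $1/k$ on $\mathbb T$. Moving each point by $O(1/k)$ changes $I_k$ by at most a constant factor. We call $x$ *spread* if $n\le H$ and

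$$k_jI_{k_j}(x)\le L\Omega^{-2}\qquad\text{for all }j.$$

Any $\delta/2$-separated sequence of length at most $H$ is spread.

We use two consequences of summation by parts. First, if $\Sigma_n(u)=\sum_{t<n}\phi(x_t+u)$, then

$$\Big|\sum_{t<n}\phi(x'_t)\Big|\le\|\Sigma_n\|_\infty+\operatorname{var}(x'-x)\max_{t\le n}\|\Sigma'_t\|_\infty .\tag{3.1}$$

Second, let $p_t=v_t-v_{t-1}$ and suppose that $p_{t+1}-p_t=c_tv_t+e_t$ for $t<n\le H$. If the partial sums of $c_t$ are bounded by $\theta/H$ and those of $e_t$ by $\bar e$, then

$$|p_t-p_0|\lesssim \bar e+\theta\big(|v_0|/H+|p_0|\big),\qquad t\le n.\tag{3.2}$$

**Proposition 6.** *Overwhelmingly, every spread segment $x$ of an $f$-orbit has the following properties. For $j\le J$, $i=1,2,3$ and every sequence $x'$ with $\operatorname{var}(x'-x)\lesssim1/k_j$, all partial sums satisfy*

$$\Big|\sum_tV_j^{(i)}(x'_t)\Big|\lesssim\Omega^2k_j^{\,i-3/2}I_{k_j}(x)^{1/2}\log T .\tag{3.3}$$

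*The $f_j$-orbits $x^j$ with the same initial condition satisfy $\operatorname{var}(x^j-x^{j-1})\le1/k_j$. The corresponding statements hold for each $f_{J'}$, on an event depending only on $V_1,\dots,V_{J'}$.*

*Proof.* If $k_jI_{k_j}\le L^2\Omega^{-2}$, the right side of (3.3) is $o\big(\theta k_j^{i-2}/(H\log T)\big)$.

Let $\mathcal X(j,n)$ be the set of initial conditions whose segments of length $n$ satisfy $k_iI_{k_i}(x^{i-1})\le L^2\Omega^{-2}$ for all $i\le j$. It depends only on $V_1,\dots,V_{j-1}$. Let $E_j$ be the event that (1.2) holds for $U_j$ at the points $k_jx^{j-1}_t$, up to a constant and for derivatives of order at most $4$, for all $n\le H$ and all initial conditions in $\mathcal X(j,n)$.

Assume $E_1,\dots,E_j$ and start in $\mathcal X(j,n)$. We claim that $\operatorname{var}(x^i-x^{i-1})\le1/k_i$ for $i\le j$, up to and including time $n$. Suppose this holds up to a time $t<n$. By (3.1), the partial sums of $V_i'$ and $V_i''$ are then controlled along the orbits $x^{i'}$ with $i-1\le i'\le j$, and along their convex combinations. The difference $v=x^i-x^{i-1}$ thus satisfies the hypotheses of (3.2) with $v_0=p_0=0$ and $\bar e=\theta/(k_iH)$. This extends the claim to time $t+1$.

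The same induction shows that moving the initial condition by $T^{-10}$ moves $x^j$ by at most $T^{-8}$. So $E_{j+1}$ need only be checked on a $T^{-10}$-net of $\mathcal X(j+1,n)$, and this net is independent of $U_{j+1}$. By (1.2), all the $E_j$ hold overwhelmingly.

Finally, let $x=x^J$ be spread of length $n$. If its initial condition lies in $\mathcal X(J,n')$ with $n'<n$, the claim gives $|x_t-x^{i-1}_t|\lesssim1/k_i$ for $t\le n'$. Hence $I_{k_i}(x^{i-1})\lesssim I_{k_i}(x)$ for length $n'+1$, and the initial condition lies in $\mathcal X(J,n'+1)$. By induction it lies in $\mathcal X(J,n)$, and (3.1) gives (3.3). ∎

In particular, solutions of the linearized equation along a spread segment satisfy (3.2) with $\bar e=0$.

### 3.2. Resonance zones

Work on the cylinder, and write $z_t=(x_t,y_t)=f^tz$. For a reduced fraction $p/q$ define

$$D(z)=x_q-x_0-p,\qquad \Phi(z)=y_q-y_0=\sum_{t<q}V'(x_t).$$

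Then $D(fz)-D(z)=\Phi(fz)$. The *zone* of $p/q$ is $\{|D|\le\delta\}$, and its *wide zone* is $\{|D|\le2\delta\}$.

**Proposition 7.** *Overwhelmingly, the following hold for $f$, and likewise for each $f_j$, whenever $q\le H$.*

1. *On each vertical line the wide zone is an interval on which $\partial_yD\in[q/2,2q]$. Below it $D<-2\delta$, and above it $D>2\delta$.*
2. *In the wide zone, $x_t-x_{t'}-n=(1+o(1))\big((t-t')p/q-n\big)$ for $0\le t,t'<q$ and $n\in\mathbb Z$.*
3. *Let $z,z'$ lie in the wide zone, with $d:=|x_0-x'_0|+|D(z)-D(z')|\lesssim1/q$. Then for $n\le q$,*
$$\Big|\sum_{t<n}\big(V'(x_t)-V'(x'_t)\big)\Big|\prec\Omega^2\sqrt{qd},\qquad\text{and}\qquad|\Phi(z)|\prec\Omega^2 .$$
4. *Let $|t|\le3H$. If $|D(z)|\le\delta$, then $|D(z_t)|\le2\delta$. If $\pm D(z)\ge\delta$, then $\pm D(z_t)\ge\delta/2$.*

*Proof.* We use induction on $q$. Call the zones of smaller denominator *earlier*.

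Let $z$ lie in an earlier zone $p'/q'$, and write $q=iq'+i'$ with $0\le i'<q'$. Parts 2 and 4 for $p'/q'$ give

$$D(z)=(1+o(1))\,q\,(p'/q'-p/q)+O(\delta H/q').$$

So $D(z)$ has the sign of $p'/q'-p/q$, and $|D(z)|\ge1/(2q')>2\delta$. The same computation at previous stages shows that the earlier zones are disjoint and ordered like their fractions.

If $z$ lies outside the earlier zones, part 4 shows that $x_0,\dots,x_{q-1}$ are $\delta/2$-separated. For unreduced fractions, one adds several terms of the same sign. The segment is therefore spread, and (3.2) gives $\partial_yD=q(1+O(\theta))$. Thus $D$ increases along each vertical gap between earlier zones. This proves part 1, and places the wide zone in the gap that corresponds to $p/q$. For $q=1$ the assertion is immediate.

The wide zone is now an annulus with coordinates $(x_0,D)$. By (3.2), for $0\le t\le q$,

$$\partial x_t/\partial x_0=1+O(\theta),\qquad \partial x_t/\partial D=O(1),\tag{3.4}$$

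and both sequences have bounded variation.

On the curve $D=0$, the action $\sum_{t<q}\big(\frac12y_{t+1}^2+V(x_t)\big)$ has derivative $\Phi$ with respect to $x_0$. As in Birkhoff's classical argument [2], a critical point gives a periodic orbit. All its points lie on the curve $D=0$. By the position of that curve among the earlier zones, they are ordered as for the rotation by $p/q$. The maps $x_0\mapsto x_t$ on this curve permute the gaps of the orbit transitively, so by (3.4) every gap equals $(1+O(\theta))/q$. Comparing any point of the wide zone with the nearest periodic point, again by (3.4), proves part 2.

Part 2 gives $I_k\lesssim q+q^2/k$. For part 3, join $z$ to $z'$ by a segment in the coordinates $(x_0,D)$, and use (3.3), (3.4) and summation by parts. A scale $k_j\le q$ contributes $\prec\Omega^2qd$. A scale $k_j>q$ contributes $\prec\Omega^2\sqrt q\,\min(d\sqrt{k_j},1/\sqrt{k_j})$. This proves the first bound. The second follows because $\Phi$ vanishes on the periodic orbit.

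Since $\Phi(fz)-\Phi(z)=V'(x_q)-V'(x_0)$ and $\delta\|V''\|_\infty\ll\Omega^2$, we have $|D(fz)-D(z)|\prec\Omega^2$ whenever $z$ or $fz$ lies in the wide zone. An orbit cannot jump over the zone, since the image of the connected set $\{D\ge\delta/2\}$ misses $\{D=0\}$ and is unbounded above. The same holds for $f^{-1}$ and for the opposite sign. As $\Omega^2H$ is smaller than $\delta$ by a power of $T$, part 4 follows. ∎

### 3.3. A passage through each zone

**Proposition 8.** *Overwhelmingly, each zone with $q\le H$ contains a vertical segment $\{x=x^*,\ |D|\le\delta\}$, called its* gate, *with the following property. For $z$ in the gate and $|t|\le H$, the force $\Phi(z_t)$ has constant sign and*

$$|\Phi(z_t)|\ge b:=\Omega^2/(4\Lambda).$$

*Proof.* Choose $j$ with $\Lambda q\le k_j<\Lambda^2q$, put $\sigma=\Omega^2(q/k_j)^{1/2}\ge4b$, and condition on $V_1,\dots,V_{j-1}$.

Consider segments of length $q$ for $f_{j-1}$ that start on its curve $D=0$. Take their initial positions $3/k_j$ apart, in an interval of length $1/(10q)$. There are $\gtrsim\Lambda$ of them. By Proposition 7 and (3.4), all their points are more than $1/k_j$ apart. The sums of $V_j'$ along them are therefore independent centered normal variables of variance $\sigma^2$. With probability $1-e^{-c\Lambda}$, one of these segments, $\bar x$, satisfies

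$$\Big|\sum_{t<q}(V_1+\dots+V_j)'(\bar x_t)\Big|\ge\sigma .$$

Put $x^*=\bar x_0$, and let $x$ be the $f$-segment with $x_0=x^*$ and $D=0$. By (3.3), the partial sums of $\sum_{i\ge j}V_i'$ along $x$ are $O(\sigma\log T)$. By (3.2), $\operatorname{var}(x-x^{j-1})\prec q\sigma\ll\delta$. So $x^{j-1}$ starts in the zone of $f_{j-1}$, and (3.4) gives $\operatorname{var}(x-\bar x)\prec q\sigma$.

By (3.3), replacing $\bar x$ with $x$ changes the displayed sum by $\prec q\sigma\cdot\sigma k_j=o(\sigma)$. The scales beyond $j$ add $O(\sigma\Lambda^{-1/2}\log T)$. Hence $|\Phi|\ge\sigma/2$ at the center of the gate.

Now start anywhere in the gate. At times $|t|\le2H$ divisible by $q$, the orbit lies in the wide zone with $|x_t-x^*|\lesssim1/(Lq)$ modulo $1$. By part 3 of Proposition 7, $\Phi(z_t)$ differs from its central value by $\prec\Omega^2L^{-1/2}$. For $n<q$, the difference $\Phi(z_{t+n})-\Phi(z_t)$ is the sum in part 3 for the points $z_{t+q}$ and $z_t$, so it obeys the same bound. ∎

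From now on we fix a potential $V$ with all the properties above. Let $\mathcal N\subset\mathbb T^2$ be the closure of the complement of the zones with $q\le H$, and let $\mathcal C$ be the union of $\mathcal N$ and the gates. Put

$$w=L^7\ell,\qquad t_c=\lceil2w/b\rceil+1\le L^{-300}T .$$

A spread segment is *clear* if its positions are $w$-separated.

**Proposition 9.** *The set $\mathcal C$ is connected, and $\mathcal N$ has area at least $1-4/L$. For $z\in\mathcal C$, the segment $(z_t)_{|t|<H/2}$ is spread and has these properties.*

1. *There is a possibly empty* turning interval *of at most $t_c$ times, such that the parts before it and after it are each clear.*
2. *Every subsegment of length at most $t_c$ has $I_{1/\ell}\lesssim t_c$.*
3. *Any two of its points differ by at least $w$ in $x$ or by at least $b$ in $y$.*

*Proof.* The set $\mathcal N$ is a union of annuli, and consecutive annuli are joined by gates. A zone has area at most $4\delta/q$, which gives the area bound. For $z\in\mathcal N$ the positions are $\delta/2$-separated, and everything follows.

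Let $z$ lie in the gate of $p/q$. Split the times into their $q$ residue classes. Each class stays within $O(1/(Lq))$ of its initial position, so different classes remain $1/(2q)$ apart. Within a class, the successive increments of $x$ are the numbers $D(z_t)$, and those of $y$ are the numbers $\Phi(z_t)$. This gives part 3.

By Proposition 8, $D(z_t)$ is monotone in $t$ with slope at least $b$. Taking $\{t:|D(z_t)|\le w\}$ as the turning interval gives part 1.

Each class consists of at most two monotone pieces. In such a piece, the $i$-th increment counted from the turning point is at least $(i-1)qb$ in absolute value. A subsegment of length $n$ therefore has

$$I_k\lesssim n+\frac{\log T}{kb}\qquad(k\ge4q).$$

For $k<4q$ it has $I_k\lesssim H^2/k$. These bounds give spreadness and part 2. ∎

## 4. The Markov chain

We now add the remaining parts of the perturbation and prove equidistribution in the presence of noise.

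### 4.1. Local coordinates

Let $U_*$ be a standard field of period $1/\ell$, and set

$$V_*(x)=\ell^sU_*(x/\ell),\qquad W=V+V_*,\qquad F=F_W .$$

Overwhelmingly, $\|V_*\|_{C^{r+1}}\prec\ell^{\,s-r-1}$.

Let $(x_t,y_t)$ be a spread segment of $f$. At time $t$ introduce coordinates $(X,Y)$ by

$$x=x_t+\ell X,\qquad y=y_t+\rho\big(Y+B_t(X)\big),\qquad B_t(X)=\frac1\rho\sum_{t'<t}\big(V'(x_{t'}+\ell X)-V'(x_{t'})\big).$$

By (3.3), $|B_t'|$ and $|B_t''|$ are $O(\theta)$, and $B_t(0)=0$.

**Proposition 10.** *Let $h_t$ be area-preserving diffeomorphisms, independent of $V_*$, with $\|h_t-\mathrm{id}\|_{C^1}\le T^{-10}$. Consider the successive maps $h_t\circ F$ in the box $|X|,|Y|\le L^6$.*

1. *If the segment is clear, then conditionally on the $h_t$ they coincide there with steps of the model of Section 2.*
2. *If the segment has length at most $t_c$ and $I_{1/\ell}\lesssim t_c$, then overwhelmingly their compositions move every point with $|X|,|Y|\le L^5$ by $o(1)$.*

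*Proof.* In these coordinates $F$ is the kick with $G_t(X)=U_*'(x_t/\ell+X)$, followed by

$$X'=X+\big(Y+B_{t+1}(X)\big)/T,\qquad Y'=Y+B_{t+1}(X)-B_{t+1}(X').$$

This map, composed with $h_t$, preserves area and is within $O(\theta L^6/T)$ of $S$ in $C^1$ on a box three times as large. Cutting off its generating function extends it from the doubled box to a drift.

For a clear segment the intervals $|x-x_t|\le3L^6\ell$ are more than $\ell$ apart. The restrictions of the $G_t$ are then independent, and they extend to independent fields. This proves part 1.

In part 2, $X$ has total variation $O(L^5t_c/T)=o(1)$ as long as $|Y|\le2L^5$. By (1.2) and (3.1), the kicks then add up to $\prec(t_c/T)^{1/2}=o(1)$. Induction on time completes the proof. ∎

### 4.2. The fine perturbation and the operator $Q$

Put $N=T^{30}$ and $\eta=N^{-8m-20}$. Divide $\mathbb T^2$ into square *cells* of side $N^{-6}$. Attach to the cells independent vectors $\zeta_c$, uniform in $[-\eta,\eta]^2$.

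In each cell, take the linear Hamiltonian that generates translation by $\zeta_c$ and vanishes at the center. Cut it off within distance $N^{-8}$ of the boundary. Let $h$ be the time-one map of the sum, and put $g=F\circ h$.

Then $\|h-\mathrm{id}\|_{C^m}\le N^{-10}$. In each cell, $h$ is translation by $\zeta_c$ outside a *margin*, and the margins have total area $O(N^{-2})$. In Section 2 we take $T^A=\eta^{-2}$.

Choose a set $\mathcal C_0\subset\mathcal C$ with one point in each rectangle meeting $\mathcal C$ of a grid of mesh about $\ell/4\times\rho/4$. It has $O(T^5)$ points. Put $\Delta=LT$. For $0\le i\lesssim\log T$, let $\mathcal R_i$ be the set of $(x,y)$ such that

$$|x-x_t|\le\ell(L^2+50iL^3),\qquad|y-y_t|\le\rho(L^2+iL)$$

for some point $(x_t,y_t)=f^tz$ with $z\in\mathcal C_0$ and $|t|\le L^2T+20i\Delta$.

A cell is *active* if it meets $\mathcal R_0$. Let $Q$ be the Markov operator that applies $F\circ h$ with the vectors of the active cells redrawn at each step. It depends on $V_*$ and on the vectors of the other cells. As an average of area-preserving maps, it is doubly stochastic.

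### 4.3. A Poincaré inequality

For a function $\varphi$ put $\mathcal D(\varphi)=\iint|\varphi(z')-\varphi(z)|\,Q(z,dz')\,dz$.

**Proposition 11.** *There is a random variable $\Xi\ge0$ with $\mathbb E\,\Xi\lesssim1/L$ such that every real $\varphi$ with $|\varphi|\le1$ and $\int\varphi=0$ satisfies*

$$\|\varphi\|_1\lesssim T^{12}\mathcal D(\varphi)+\Xi .$$

*Proof.* Let $R(z)$ be the rectangle centered at $z$ with half-sides $\ell$ and $\rho$. Its area is at least $T^{-5}$. Write $\operatorname{osc}_R\varphi$ for the mean of $|\varphi(z')-\varphi(z'')|$ over $z',z''\in R$. We claim that for $z\in\mathcal C_0$,

$$\operatorname{osc}_{R(z)}\varphi\lesssim T^7\mathcal D(\varphi)+\Xi_z,\qquad\mathbb E\,\Xi_z\lesssim T^{-10},\tag{4.1}$$

where $\Xi_z$ does not depend on $\varphi$.

*Suppose first that the forward segment from $z$ is clear.* Run the chain for the $\prec LT$ steps of Proposition 5, with $E=10$. Condition on the redrawn maps, except at the start and at the end of each window. Let $K(z',\cdot)$ be the resulting kernel.

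In local coordinates, translation by a uniform vector is a blur, after $B_t$ is cut off outside the box. By Proposition 10, a trajectory from $3R(z)$ follows the model of Pro 5 unless it leaves $\mathcal R_0$ or the coordinate box, or lies in a margin at a blur. The first two events have negligible probability. By double stochasticity, the last has probability $O(T^5N^{-2})$ when the starting point is uniform in $3R(z)$.

It follows that the expected proportion of pairs $z',z''\in3R(z)$ with $\|K(z',\cdot)-K(z'',\cdot)\|_1>3/2$ is $O(T^{-10})$. For all other pairs the kernels share mass $1/4$, so

$$|\varphi(z')-\varphi(z'')|\le4e(z')+4e(z''),\qquad e(z')=\int|\varphi(u)-\varphi(z')|\,K(z',du).$$

Averaged over the conditioned maps, $\int e\le T^2\mathcal D(\varphi)$. This proves (4.1), even for $3R(z)$.

*Suppose next that the backward segment is clear.* Apply the same argument to the adjoint chain, conjugated by the reversing involution. The functional $\mathcal D$ is unchanged by taking adjoints.

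*Otherwise, time $0$ lies in the turning interval.* The forward segment from $z_{t_c}$ is then clear, and the first case applies to it. By part 2 of Proposition 10, overwhelmingly $t_c$ steps of the chain carry $R(z)$ into $3R(z_{t_c})$. These steps preserve area, so (4.1) follows.

The rectangles $R(z)$, $z\in\mathcal C_0$, cover the connected set $\mathcal C$. Those coming from neighboring grid rectangles overlap in a fixed fraction of their area. Summing (4.1) along simple chains shows that $\varphi$ is within $O(T^{12}\mathcal D(\varphi)+\sum\Xi_z)$ of a constant in $L^1(\mathcal N)$. Since the complement of $\mathcal N$ has area $O(1/L)$ and $\varphi$ has mean zero, we may take $\Xi=1/L+\sum\Xi_z$. ∎

**Corollary 2.** *Let $\varphi$ be a fixed real function with $|\varphi|\le1$ and mean zero. The chain started from the uniform distribution satisfies*

$$\mathbb E\Big|\frac1N\sum_{t<N}\varphi(z_t)\Big|^2\lesssim\frac1L .$$

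*Proof.* For $k\le N$ put $\varphi_k=N^{-1}\sum_{t<k}Q^t\varphi$. This function has mean zero, is bounded by $1$, and satisfies $|\varphi_k-Q\varphi_k|\le2/N$. Hence

$$\mathcal D(\varphi_k)^2\le2\langle\varphi_k,\varphi_k-Q\varphi_k\rangle\le4/N,$$

and Proposition 11 gives $\mathbb E\|\varphi_k\|_1\lesssim1/L$. By stationarity, the left side of the assertion is at most $2N^{-1}\sum_{k\le N}\mathbb E\langle\varphi,\varphi_k\rangle$. ∎

## 5. Removing the noise

The purpose of this section is to pass from $Q$ to $g$. Here $z_t=g^tz_0$, $0\le t\le N$, denotes an orbit with uniform initial point. Each $z_t$ is uniform and independent of the perturbation.

We have no information about the dynamics in most of a resonance zone, and an orbit could conceivably come out of one and retrace its own past. We exclude this by induction on the return time.

### 5.1. Three properties of a typical orbit

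Two points are *near* if their distance is at most $10N^{-6}$. Let $i_*=\lceil\log_2N\rceil$. Consider the clear subsegments of length $4\Delta$ of the segments in Proposition 9 with initial point in $\mathcal C_0$. Let $\mathcal A$ be the union of the boxes $|X|,|Y|\le L^4$ around their first points.

**Proposition 12.** *With probability $1-O(1/N)$, the following hold for all $i\le i_*+1$. In parts 1 and 2 the orbit is continued beyond $N$ if necessary.*

1. *If $z_u\in\mathcal R_i$ and $u<t\le u+20\Delta$, then $|z_t-z_u|>\rho$, and the $T^{-4}$-neighborhood of $z_t$ lies in $\mathcal R_{i+1}$.*
2. *If $z_u\in\mathcal R_i$, then $(u,u+20\Delta)$ contains $4\Delta$ consecutive times at which the orbit lies in $\mathcal A$.*
3. *There are no times $u<p<p'<v\le N$ such that $z_u$ is near $z_v$, $z_p\in\mathcal A$, $\Delta\le p'-p\le4\Delta$, and the cells of $z_p$ and $z_{p'}$ are each visited only once during $[u,v]$.*

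*Proof.* Take a reference orbit witnessing $z_u\in\mathcal R_i$. Its next $20\Delta$ steps consist of at most two clear pieces and a part of the turning interval.

By Proposition 10, from any fixed point of the box $|X|,|Y|\le L^4$ at the start of a piece, the deviation in $y$ overwhelmingly changes by $\prec\rho L^{1/2}$ along that piece. Since $z_t$ is independent of the perturbation, a union bound over all pieces and times gives the same along the actual orbit.

During the $20\Delta$ steps, the deviation therefore changes by $o(\rho L)$ in $y$ and by at most $40\ell L^3$ in $x$. This proves the inclusion in part 1. The distance bound follows from part 3 of Proposition 9, because $w\gg\ell L^4$ and $b\gg\rho L^4$. One of the intervals $[1,8\Delta]$ and $[10\Delta,18\Delta]$ avoids the turning interval, which gives part 2.

For part 3, first discard the event that some $z_t$ lies in a margin. It has probability $O(1/N)$. Fix the four times. Define a modified orbit that uses $h$ at all times except $p$ and $p'$, where it is translated by new independent uniform vectors $\zeta$ and $\zeta'$.

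On the event that the two cells are visited only once, the true and modified paths on $[u,v]$ have the same law. To see this, fix the two cells and exchange their vectors with $\zeta$ and $\zeta'$.

Condition on $z_p\in\mathcal A$, on $V_*$ and on $h$. Let $\varrho$ be the density of $z_{p'}+\zeta'$ for the modified orbit. If $Z,Z'$ are two copies of $z_{p'}$ obtained from independent copies of $\zeta$, then

$$\|\varrho\|_2^2\lesssim\eta^{-2}\,\mathbb P(|Z-Z'|\le3\eta).$$

In local coordinates this distance becomes $O(\eta/\rho)$. Propositions 10 and 2 then show that the average of $\|\varrho\|_2^2$ over $V_*$ is $O(T^{10}\rho^{-2})$, which is at most $T^{18}$.

Under the conditioning, $z_u$ is fixed and the evolution from $p'$ to $v$ is a fixed area-preserving map. By the Cauchy–Schwarz inequality, $z_v$ is near $z_u$ with probability $O(T^9N^{-6})$. There are $O(N^4)$ choices of the four times. ∎

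### 5.2. Doubling the return time

**Proposition 13.** *An orbit with the three properties above visits no active cell twice.*

*Proof.* For $0\le j\le i_*$ we prove the statement

$(\mathrm H_j)$: there are no $u<v\le N$ with $v-u\le2^j$, $z_u\in\mathcal R_{i_*+1-j}$, and $z_u$ near $z_v$.

The case $j=0$ follows from property 1. The case $j=i_*$ proves the proposition, since active cells lie in $\mathcal R_1$.

Assume $(\mathrm H_j)$ and let $u,v$ violate $(\mathrm H_{j+1})$. By property 1, $v-u>20\Delta$. Moreover, $(\mathrm H_j)$ and property 1 apply to every orbit point within $T^{-4}$ of some $z_p$ with $u<p\le u+20\Delta$.

For such a time $p$, call another time in $[u,v]$ a *partner* of $p$ if the orbit is then in the same cell. By property 1, a partner is later than $p+20\Delta$. It is not $v$, because $z_v$ is near $z_u$. By $(\mathrm H_j)$, any two visits to this cell are more than $2^j$ apart. As $v-u\le2^{j+1}$, the time $p$ has at most one partner, and it lies in $(u+2^j,v)$.

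Suppose that $p$ and $p+1$ have partners $t$ and $t'$. Since $g$ is $3$-Lipschitz, $z_{t+1}$ is near $z_{t'}$. Also $|t+1-t'|\le2^j$, so $(\mathrm H_j)$ forces $t'=t+1$.

Take the $4\Delta$ consecutive times given by property 2. Consider the block of the first $\Delta+2$ of them and the block of the last $\Delta+2$. If each block contains a time without a partner, these two times together with $u$ and $v$ contradict property 3.

Otherwise every time in one block $p_0,\dots,p_0+\Delta+1$ has a partner, and the partners are consecutive times $t_0,\dots,t_0+\Delta+1$. Then $z_{p_0}$ is near $z_{t_0}$. The cells visited at times $p_0+1$ and $p_0+\Delta+1$ are visited only once during $[p_0,t_0]$, because their only partners come after $t_0$. This again contradicts property 3. ∎

### 5.3. Proof of Theorem 1

Reveal the vector of each active cell when the orbit first enters it. Until an active cell is repeated, the orbit of $g$ has the same law as the chain $Q$. By Propositions 12 and 13, the two laws on $[0,N]$ differ by $O(1/N)$ in total variation.

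Write $A_N\varphi=N^{-1}\sum_{t<N}\varphi\circ g^t$. Corollary 2 now gives $\mathbb E\|A_N\chi\|_2\lesssim L^{-1/2}$, uniformly over the nonconstant characters $\chi$ of $\mathbb T^2$.

Sum this over the $O(L^{1/5})$ such characters of degree at most $L^{1/10}$. By Markov's inequality, there is a realization of $V_*$ and $h$ for which the sum of the norms is $O(L^{-3/10})$ and (1.2) holds for $U_*$ with $n=1$. For this realization, $\|g-F_0\|_{C^r}$ and $\|h-\mathrm{id}\|_{C^m}$ are at most $T^{-c_1}$ for some $c_1>0$.

A Lipschitz function $\varphi$ differs from its Fejér mean of degree $L^{1/10}$ by $\prec L^{-1/10}\operatorname{Lip}(\varphi)$. Its nonconstant Fourier coefficients are $O(\operatorname{Lip}(\varphi))$. Hence, for $T$ large,

$$\Big\|A_N\varphi-\int\varphi\Big\|_2\le L^{-1/20}\operatorname{Lip}(\varphi).$$

Taking $T=\lceil\varepsilon^{-1/c_1}\rceil$ proves the theorem. ∎
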